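\documentclass[11pt,letterpaper]{amsart}
\usepackage{fullpage,amsmath,amssymb}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\newtheorem{mainthm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Temp}{\mathrm{Temp}}
\newcommand{\TO}{\mathrm{Temp}^{O}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\wG}{\widetilde{G}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}

\begin{document}

\title{The Plancherel formula for tensor products of exceptional representations of $GL(n)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\theta$ and $\theta'$ be exceptional representations of the metaplectic double cover of $GL(n)$ over a $p$-adic field, with $n$ and $p$ arbitrary. We decompose the unitary representation $\theta\otimes\theta'$. It is multiplicity free, and its spectrum consists of tempered representations with orthogonal Langlands parameter. The spectral projections are the symmetric square Rankin-Selberg integrals at $s=1$, and the Plancherel density is the exterior square $\gamma$-factor at $s=0$. We then show that the central root number separates the spectrum of $\Sym^2\theta$ from that of $\wedge^2\theta$.
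\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a finite extension of $\mathbb{Q}_p$, and let $\theta$ and $\theta'$ be exceptional representations of the metaplectic double cover of $G=GL_n(F)$, in the sense of Kazhdan and Patterson \cite{KP}, normalized as in \S\ref{sec:exc}. They are unitary and genuine, so their Hilbert tensor product $\theta\widehat{\otimes}\theta'$ is a unitary representation of $G$. It underlies the Rankin-Selberg theory of the symmetric square $L$-function. This paper answers two questions about it. The first is to find its spectral decomposition.

We need some notation. Let $q$ be the order of the residue field, $\psi$ an unramified additive character of $F$, and $\phi_\pi$ the Langlands parameter of $\pi$. For a representation $r$ of $GL_n(\C)$ we put
\[
\gamma^*(0,\pi,r,\psi)=\lim_{s\to0}(1-q^{-s})^{-d}\gamma(s,r\circ\phi_\pi,\psi),
\]
where $d$ is the order of vanishing at $s=0$. Let $\Temp$ be the tempered dual of $G$, and $\TO$ the subset on which $\phi_\pi$ preserves a non-degenerate quadratic form. A tempered representation is induced from square integrable representations, and we call it \emph{regular} if these are pairwise inequivalent. A regular element of $\TO$ has the form
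\[
\pi=(\sigma_1\times\sigma_1^\vee)\times\dots\times(\sigma_a\times\sigma_a^\vee)\times\sigma'_1\times\dots\times\sigma'_b ,
\]
where the $\sigma'_j$ have orthogonal parameters. Replacing $\sigma_i$ by $\sigma_i[z_i]=\sigma_i\otimes z_i^{\mathrm{val}\det}$ with $|z_i|=1$ gives coordinates on $\TO$ near $\pi$. We define a measure on $\TO$, carried by the regular elements, by
\begin{equation}\label{eq:muO}
d\mu_O(\pi)=2^{-b}\,|\gamma^*(0,\pi,\wedge^2,\psi)|\,dz_1\cdots dz_a,
\end{equation}
where the unit circle has mass one. If $n$ is even we put $X=\TO$. If $n$ is odd, then $\theta\otimes\theta'$ has a central character, and $X$ denotes the set of $\pi\in\TO$ with that central character.

\begin{mainthm}[The Plancherel formula]\label{thm:1}
For every $\pi\in X$, the symmetric square Rankin-Selberg integral at $s=1$ defines a non-zero $G$-map $\cT_\pi:\theta\otimes\theta'\to\pi$ (Definition \ref{def:T}). Give $\pi$ the inner product of its Kirillov model. There is a constant $c>0$, equal to $1$ if $p\ne2$, such that
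\[
\langle x,x'\rangle=c\int_X\langle\cT_\pi x,\cT_\pi x'\rangle\,d\mu_O(\pi)\qquad\text{for all } x,x'\in\theta\otimes\theta'.
\]
The maps $\cT_\pi$ induce an isomorphism of unitary representations
\[
\theta\widehat{\otimes}\theta'\simeq\int_X^{\oplus}\pi\,d\mu_O(\pi).
\]
\end{mainthm}

In particular the irreducible summands of $\theta\widehat\otimes\theta'$ are the members of $X$ induced from pairwise inequivalent square integrable representations of orthogonal type. Since $\wedge^2$ is the adjoint representation of $O_n(\C)$, the measure \eqref{eq:muO} has the shape of the Plancherel measure of a symplectic or even orthogonal group \cite{HII,BP3}. Theorem \ref{thm:1} is thus a statement of the kind conjectured by Sakellaridis and Venkatesh \cite{SV} for spherical varieties, with $\theta\widehat\otimes\theta'$ in the place of the $L^2$-space and $O_n(\C)$ as the dual group.

The second question is how the spectrum of $\theta\widehat\otimes\theta$ is shared between symmetric and alternating tensors. Let $\chi_a=(a,\cdot)_F$ be the character given by the Hilbert symbol. Put $l=\lfloor (n-1)/2\rfloor$, and for $\pi\in\TO$ with central character $\omega_\pi$ define the sign
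\[
\epsilon(\pi)=\frac{\varepsilon(\frac12,\pi,\psi)}{\varepsilon(\frac12,\chi_{-1},\psi)^l\,\varepsilon(\frac12,\omega_\pi\chi_{-1}^l,\psi)} .
\]

\begin{mainthm}[The root number dichotomy]\label{thm:2}
Let $\theta'=\theta$. For every $\pi\in X$ we have
\[
\cT_\pi(v'\otimes v)=\epsilon(\pi)\,\cT_\pi(v\otimes v').
\]
Hence the completions of $\Sym^2\theta$ and $\wedge^2\theta$ are the direct integrals of the $\pi\in X$ with $\epsilon(\pi)=1$ and with $\epsilon(\pi)=-1$, respectively.
\end{mainthm}

Suppose for example that $p\neq2$ and that $\pi\in X$ has trivial central character. Then $\epsilon(\pi)=\varepsilon(\frac12,\pi,\psi)$. By a theorem of Deligne (\cite{De}, \cite[\S5]{GGP}), $\pi$ lies in the spectrum of $\Sym^2\theta$ if and only if $\phi_\pi$ lifts to $\mathrm{Spin}_n(\C)$. Root numbers play a similar role for trilinear forms on $GL_2$ in the work of Prasad \cite{Pr}, and for linear periods in the work of Lapid and Mao \cite{LM}.

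The representation $\theta\otimes\theta'$ arose in the work of Bump and Ginzburg \cite{BG}, where the residue of the symmetric square $L$-function is a period against two theta functions. Takeda \cite{Tak} treated the twisted $L$-function. Savin \cite{Sa} determined the spherical quotients of $\theta\otimes\theta'$ for $n=3$, and Kable \cite{Ka01} began the study of general $n$. Yamana \cite{Ya} built the local theory of the integrals and proved that unitary quotients have multiplicity one. Kaplan \cite{Kap} described the generic quotients; see also \cite{KY}. These results concern the smooth quotients one at a time. They do not say which quotients contribute to the Hilbert space, or with what weight. The starting point of this paper is the work of Jo \cite{Jo}, who used $\theta\otimes\theta'$ to compute the local $L$-factors for $n=2$ and $p\ne2$, and proved stability of the $\gamma$-factors in that case.

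Our model is the Plancherel formula of Beuzart-Plessis \cite{BP2} for $GL_n(F)\backslash GL_n(E)$, which Duhamel \cite{Du} adapted to Shalika and linear periods. From there we take the plan of combining the Whittaker-Plancherel formula, a local functional equation and a limit of measures on $\Temp$. The main new ingredient is an exceptional representation $\theta^\sharp$ of the cover of $GL_{n+1}(F)$, whose vectors replace the good sections of \cite{Ya,Jo}. The unfolding of Bump and Ginzburg then becomes an isometry from $\theta^\sharp\otimes\theta'$ to the Whittaker space of $G$. There are two such isometries, and the functional equation compares them. Moreover $\theta$ occurs in a Jacquet module of $\theta^\sharp$, so the inner product of $\theta\otimes\theta'$ can be read off from the asymptotics of matrix coefficients of $\theta^\sharp\otimes\theta'$ along the center of $G$.

We only consider $p$-adic fields. For $p=2$ we do not compute the constant $c$. We need the Rankin-Selberg $\gamma$-factor only up to a phase and an exponential that does not depend on $\pi$, and we determine it to that extent.

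Section \ref{sec:RS} constructs the two isometries and the Rankin-Selberg integrals. Section \ref{sec:FE} proves the functional equation. Theorem \ref{thm:1} is proved in Section \ref{sec:Pl}, and Theorem \ref{thm:2} in Section \ref{sec:sign}.

\section{Exceptional Representations and Rankin-Selberg Integrals}\label{sec:RS}

\subsection{The metaplectic group}
Let $\mathcal{O}$ be the ring of integers of $F$ and $\varpi$ a uniformizer. In $G_m=GL_m(F)$ we have the center $Z_m$, the subgroup $K_m=GL_m(\mathcal{O})$, and the upper triangular subgroup $T_mN_m$, with modulus character $\delta_m(t)=\prod_{i<j}|t_i/t_j|$. We put $\|t\|=\max_i|t_i|^{\pm1}$ and write $e_{ij}(x)$ for the elementary unipotent matrices. We embed $G_{m-1}$ in the upper left corner of $G_m$. Let $U_m\subset N_m$ be the subgroup of the last column, $\overline U_m$ its transpose, and $P_m=G_{m-1}U_m$. We regard $\psi$ as the character $\psi(\sum x_{i,i+1})$ of $N_m$. We give $\mathcal{O}$ volume one, $N_m$ the product measure, and $G_m$ the measure $|\det g|^{-m}\prod dg_{ij}$. The index is omitted when $m=n$.

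Let $\wG_m$ be the double cover defined by the cocycle of \cite{BLS}, with its section $\fs$. Then $\wG_{m-1}\subset\wG_m$, and $\wG_0=\{\pm1\}$. Unipotent subgroups lift uniquely, and we identify them with their lifts. We have
\begin{equation}\label{eq:cocycle}
\fs(t)\fs(t')=\fs(tt')\prod_{i<j}(t_i,t'_j)_F\qquad(t,t'\in T_m).
\end{equation}
Lifts of matrices $g,g'$ in complementary diagonal blocks have commutator $(\det g,\det g')_F$. Lifts of a scalar $z$ and of $g\in G_m$ have commutator $(z,\det g)_F^{m-1}$. The involution $\tau(g)={}^tg^{-1}$ lifts to an automorphism of $\wG_m$ \cite{Ka99}.

The subgroup $\fs(T_m^2)$ is central in $\widetilde T_m$. It is generated by the squares of the lifts of the matrices $\diag(1,\dots,a,\dots,1)$. Hence it is preserved by the Weyl group and by every lift of $\tau$.

\subsection{Exceptional representations}\label{sec:exc}
Let $\varrho$ be an irreducible genuine representation of $\widetilde T_m/\fs(T_m^2)$. The normalized induction of $\varrho\otimes\delta_m^{-1/4}$ has a unique irreducible subrepresentation, and we call the representations so obtained \emph{exceptional}. We work with smooth vectors. Jacquet modules are not normalized.

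\begin{proposition}[Kazhdan-Patterson, Kable, Kaplan, Yamana]\label{prop:facts}
Let $\theta$ be an exceptional representation of $\wG_m$.
\begin{enumerate}
\item $\theta$ is unitary and $\theta_{N_m}\simeq\varrho\otimes\delta_m^{1/4}$. If $m$ is even, $\theta$ is unique. If $m$ is odd, $\theta$ is determined by its central character, and twisting by quadratic characters of the determinant permutes the exceptional representations simply transitively.
\item As a representation of $\wG_{m-1}$, the module $\theta_{U_m}\otimes|\det|^{-1/4}$ is exceptional if $m$ is odd. If $m$ is even, it is the direct sum of all exceptional representations, each taken once.
\item Let $m\ge2$. The group $U_{m-1}$ acts trivially on $\theta_{U_m,\psi}$, and $\theta^\flat=\theta_{U_m,\psi}\otimes|\det|^{-1/2}$ is an exceptional representation of $\wG_{m-2}$.
\end{enumerate}
\end{proposition}

See \cite[Theorems I.2.9 and II.2.1]{KP} and \cite[\S5]{Ka01}. The restriction $p\neq2$ in (3) was removed in \cite{Kap,Ya}.

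By (1) and Frobenius reciprocity, an irreducible genuine representation is exceptional if and only if its Jacquet module along $N_m$ is non-zero and $\fs(T_m^2)$ acts on it by $\delta_m^{1/4}$. So the class of exceptional representations is stable under complex conjugation and under lifts of $\tau$. In particular (2) and (3) have \emph{mirror images}, in which the first row replaces the last column and the exponents change sign.

Casselman's theory of matrix coefficients \cite[\S4]{Cas} applies to finite central extensions; see \cite{BJ}. Together with (1) it gives
\begin{equation}\label{eq:coef}
|\langle\theta(\fs(t))v,v'\rangle|\ll_\varepsilon\delta_m(t)^{1/4}|t_m/t_1|^{\varepsilon}\qquad(|t_1|\le\dots\le|t_m|).
\end{equation}
Thus the coefficients of $\theta$ vanish at infinity modulo the center.

\begin{lemma}\label{lem:kappa}
The lift of $\tau$ to $\wG_{n+1}$ can be chosen so that every exceptional representation $\theta$ of $\wG_n$ or $\wG_{n+1}$ carries an antiunitary operator $\kappa$ with $\kappa\theta(g)=\theta(\tau g)\kappa$ and $\kappa^2$ scalar.
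\end{lemma}

\begin{proof}
Let $m$ be the odd one of $n$ and $n+1$. For any lift, $z\mapsto\tau(z)z$ is a character of $\widetilde Z_m$ with values in $\{\pm1\}$, and it factors through $Z_m$. We make it trivial by multiplying $\tau$ by a quadratic character of the determinant. Then $\theta\circ\tau\simeq\overline\theta$ in both ranks, by Proposition \ref{prop:facts}(1). The automorphism $\tau^2$ is multiplication by a quadratic character of the determinant that is trivial on $Z_m$. So $\tau^2=1$, and $\kappa^2$ is scalar by Schur's lemma.
\end{proof}

For $x\in F^{m-1}\smallsetminus\{0\}$, let $g_x$ be any element of $\wG_{m-1}$ with last row $x$. Let $\ell:\theta\to\theta^\flat$ be the projection.

\begin{lemma}\label{lem:norm}
Let $m\geq2$. There is a unique invariant inner product on $\theta^\flat$ such that
\[
\|v\|^2=\int_{F^{m-1}}\|\ell(\theta(g_x)v)\|^2\,|\det g_x|^{-1}dx\qquad(v\in\theta).
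\]
\end{lemma}

\begin{proof}
The kernel $\theta(U_m)$ of $\theta\to\theta_{U_m}$ is the representation of $\widetilde P_m$ compactly induced from $\theta_{U_m,\psi}$. By \cite[\S3]{BZ} and \cite[\S4]{Ka01}, its invariant sesquilinear forms are the integrals, as displayed, of the forms on $\theta_{U_m,\psi}$ that transform under $\widetilde P_{m-1}$ by $|\det|$. These are the invariant forms on the irreducible representation $\theta^\flat$. This proves the formula for $v\in\theta(U_m)$.

For general $v$, let $v'$ be the average of $v$ over a compact open subgroup $U'\subset U_m$, and apply the formula to $v-v'$. The result is the integral for $v$ over the complement of the annihilator of $U'$. As $U'$ grows, $\|v'\|\to0$ by \eqref{eq:coef}. The lemma follows by monotone convergence.
\end{proof}

\subsection{Semi-Whittaker functionals}

\begin{definition}
A \emph{type} is an ordering of $1,\dots,m$ cut into consecutive blocks of length one or two, such as $(2)(3,4)(1)$. A functional $f$ on $\theta$ has this type if, whenever $i$ precedes $j$, the functional $f\circ\theta(e_{ij}(x))$ equals $\psi(x)f$ if $(i,j)$ is a block, and equals $f$ otherwise.
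\end{definition}

Conjugation by a permutation matrix reduces any type to the standard ordering. We can then remove blocks from the right by Proposition \ref{prop:facts}(2),(3), or from the left by their mirror images. This proves the following lemma, where $\theta_2$ is the exceptional representation of $\wG_2$.

\begin{lemma}\label{lem:types}
Let $\theta$ be an exceptional representation of $\wG_m$.
\begin{enumerate}
\item No non-zero functional on $\theta$ transforms under $N_m$ by a character that is non-trivial on two adjacent simple root groups.
\item The functionals of a given type form a finite-dimensional space. It is a line if there is at most one block of length one.
\item If the first block is $(i)$, the preimage of the $i$-th factor of $T_m$ acts on this space by a sum of characters $\fs(a)\mapsto\eta(a)|a|^{(m-1)/4}$ with $\eta^2=1$. If $(i)$ is the last block, the exponent changes sign.
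\item Suppose that the type of $f$ has a block of length two in the positions $i,i+1$. On the corresponding copy of $\wG_2$ we have $f(\theta(g)v)=|\det g|^{(m-2i)/4}W(g)$, where $W$ is a Whittaker function of $\theta_2$.
\end{enumerate}
\end{lemma}

If $p\neq2$, the cover splits over $K_m$, and a quadratic twist of $\theta$ is spherical \cite{KP}. The next lemma is the unramified computation of \cite{BG}.

\begin{lemma}\label{lem:unr}
Let $p\ne2$ and let $v^\circ\in\theta$ be a non-zero spherical vector. Let $f\ne0$ have a type with at most one block of length one, placed at an end. Then $f(v^\circ)\ne0$. The value $f(\theta(\fs(t))v^\circ)$ vanishes unless $t_i/t_j$ has even non-negative valuation for each block $(i,j)$. If $t\in T_m^2$ satisfies this condition, the value is $\delta(t)^{1/4}f(v^\circ)$, where $\delta$ is the modulus character of the ordering.
\end{lemma}

\begin{proof}
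For $m=2$ this is read off from the realization of $\theta_2$ by even Weil representations \cite{GPS}. As $\theta_2$ is stable under quadratic twists, the same holds for a non-zero vector that transforms under $K_2$ by a quadratic character of the determinant. In general, a torus element outside a block moves $v^\circ$ to a vector with this property for that block. By Lemma \ref{lem:types}(3),(4) we can therefore remove the entries of $t$ one block at a time. This gives the formulas, and shows that every value $f(\theta(\fs(t))v^\circ)$ vanishes if $f(v^\circ)$ does. So $f(v^\circ)\ne0$ by the Iwasawa decomposition.
\end{proof}

Given an inner product on $\theta$, we define a functional $\lambda=\lambda_\theta$ of type $\cdots(m-3,m-2)(m-1,m)$ as follows. For $m\le1$ it is an isometry $\theta\to\C$. For $m\geq2$ it is $\lambda_{\theta^\flat}\circ\ell$, where $\theta^\flat$ has the inner product of Lemma \ref{lem:norm}.

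\subsection{Two isometries}
Fix exceptional representations $\theta^\sharp$ of $\wG_{n+1}$ and $\theta'$ of $\wG_n$, with inner products. Then $V=\theta^\sharp\otimes\theta'$ is a smooth representation of $G$, and Lemma \ref{lem:kappa} gives an antiunitary operator $\kappa$ on it. For $\xi=u\otimes v$ put
\[
\Phi^+_\xi(g)=\lambda(\theta^\sharp(g)u)\,\lambda(\theta'(g)v),
\]
where any lift of $g\in G$ may be used. Then $\Phi^+_\xi(xg)=\psi(x)\Phi^+_\xi(g)$ for $x\in N$. Let $w_n$ be the antidiagonal permutation matrix. The formula $(\kappa_G\Phi)(g)=\overline{\Phi(w_n{}^tg^{-1})}$ defines an antiunitary involution of $L^2(N\backslash G,\psi)$. We put
\[
\Phi^-_\xi=\kappa_G\Phi^+_{\kappa\xi}.
\]
Explicitly $\Phi^-_\xi(g)=\lambda^-(\theta^\sharp(g)u)\,\lambda^-(\theta'(g)v)$, where the two functionals $\lambda^-$ have the types
\begin{equation}\label{eq:minus}
(n+1,1)(2,3)(4,5)\cdots\qquad\text{and}\qquad(1,2)(3,4)\cdots.
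\end{equation}
By Lemma \ref{lem:types}(2), this describes $\Phi^-$ up to a scalar.

\begin{proposition}\label{prop:isom}
The maps $\Phi^\pm:V\to L^2(N\backslash G,\psi)$ are $G$-equivariant isometries. For $t\in T$ and $k\in K$, the value $\Phi^+_\xi(tk)$ vanishes unless $|t_1/t_2|,\dots,|t_{n-1}/t_n|,|t_n|$ are bounded in terms of $\xi$, and
\begin{equation}\label{eq:Phibound}
|\Phi^+_\xi(tk)|\ll_\varepsilon\delta_n(t)^{1/2}|\det t|^{1/4}\|t\|^\varepsilon .
\end{equation}
\end{proposition}

\begin{proof}
Equivariance is clear. We show by induction on $n\geq0$ that $\Phi^+$ is isometric, the case $n=0$ being trivial. We have
\begin{equation}\label{eq:fibre}
\int_{N\backslash G}f(g)\,dg=\int_{F^n}\int_{N_{n-1}\backslash G_{n-1}}f(hg_x)\,|\det hg_x|^{-1}dh\,dx .
\end{equation}
The function $h\mapsto|\det h|^{-1/2}\Phi^+_{u\otimes v}(hg_x)$ is the function $\Phi^+$ of rank $n-1$ attached to the vector $\theta'(g_x)v\otimes\ell(\theta^\sharp(g_x)u)$. By induction its squared norm is $\|v\|^2\|\ell(\theta^\sharp(g_x)u)\|^2$. Lemma \ref{lem:norm} now gives $\|\Phi^+_{u\otimes v}\|=\|u\|\|v\|$, and we polarize in $u$ and in $v$.

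The support condition holds because $u$ and $v$ are smooth and each $(i,i+1)$ with $1\le i\le n$ is a block for one of the two functionals. After translating $\xi$ by a fixed diagonal matrix, we may assume in \eqref{eq:Phibound} that $k=1$ and $|t_1|\le\dots\le|t_n|\le1$. For such $t$, the Iwahori factorization shows that $\lambda(\theta'(\fs(t))v)$ is unchanged when $\lambda$ is averaged over a small congruence subgroup independent of $t$. It is therefore a matrix coefficient, and so is the other factor. Apply \eqref{eq:coef} and $\delta_{n+1}(t)=\delta_n(t)|\det t|$.
\end{proof}

\subsection{Rankin-Selberg integrals}\label{sec:zeta}
We identify an irreducible generic representation $\pi$ of $G$ with its $\psi$-Whittaker model. For $W\in\pi$ and $\xi\in V$ we put
\[
I^\pm(s,W,\xi)=\int_{N\backslash G}\Phi^\pm_\xi(g)\,\overline{W(g)}\,|\det g|^{\frac s2-\frac14}dg .
\]
Integrating first over $Z^2$ turns $g\mapsto\ell(\theta^\sharp(g)u)$ into a section of a representation induced from $\widetilde Z^2\widetilde P_n$. Thus $I^+$ is the integral of \cite{BG,Ya} for that section. By Proposition \ref{prop:isom}, $I^+$ converges for $\mathrm{Re}(s)\gg0$ and $I^-$ for $\mathrm{Re}(s)\ll0$.

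Let $\pi=\sigma_1\times\dots\times\sigma_r$ be tempered, with the $\sigma_j$ square integrable. Jacquet's integral extends each $W\in\pi$ to a holomorphic family of Whittaker functions $W_\nu$ of $\sigma_1|\det|^{\nu_1}\times\dots\times\sigma_r|\det|^{\nu_r}$. For each $\varepsilon>0$ we have
\begin{equation}\label{eq:Wbound}
|W_\nu(tk)|\ll\delta_n(t)^{1/2}\|t\|^\varepsilon
\end{equation}
uniformly for $\nu$ in a neighborhood of $0$. This also holds over archimedean fields \cite[\S\S2.6--2.7]{BP1}. On the support of $\Phi^+_\xi$ we have $\|t\|\ll|\det t|^{-1}$. So for tempered $\pi$, the integral $I^+$ converges for $\mathrm{Re}(s)>0$ and $I^-$ converges for $\mathrm{Re}(s)<1$.

\begin{lemma}\label{lem:nonzero}
Let $W\neq0$, and let $s$ lie in one of the half-planes of convergence just described for $I^\pm$. Then $I^\pm(s,W,\xi)\ne0$ for some $\xi$.
\end{lemma}

\begin{proof}
We treat $I^+$, the other case being its mirror image. We may assume that $W(1)\ne0$. For $0\le m\le n$, the integrals
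\[
I_m(\xi)=\int_{N_m\backslash G_m}\Phi^+_\xi(h)\overline{W(h)}\,|\det h|^{\frac s2-\frac14-(n-m)}dh
\]
converge by the same estimates. Exactly one of the two functionals $\lambda$ has the block $(m,m+1)$. Translating the corresponding vector by $y\in U_{m+1}\simeq F^m$ multiplies $\Phi^+_\xi(h)$ by $\psi(xy)$, where $x$ is the last row of $h$. By \eqref{eq:fibre} and Fourier inversion, $I_m=0$ implies $I_{m-1}=0$. But $I_0(\xi)=\Phi^+_\xi(1)\overline{W(1)}$ is not identically zero.
\end{proof}

Suppose that $p\ne2$ and that all data are spherical, with $W(1)=\Phi^\pm_\xi(1)=1$. By Lemma \ref{lem:unr}, $\Phi^+_\xi(\varpi^\mu)$ equals $\delta_n^{1/2}|\det|^{1/4}(\varpi^\mu)$ if $\mu$ is a partition with even parts, and vanishes otherwise. Shintani's formula and Littlewood's identity $\sum_{\mu\text{ even}}s_\mu(z)=\prod_{i\le j}(1-z_iz_j)^{-1}$ then give the first of the formulas
\begin{equation}\label{eq:unr}
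I^+(s,W,\xi)=\mathrm{vol}(K)L(s,\pi^\vee,\Sym^2),\qquad I^-(s,W,\xi)=\mathrm{vol}(K)L(1-s,\pi,\Sym^2)
\end{equation}
for unitary $\pi$. The second follows in the same way from \eqref{eq:minus}.

\subsection{The Whittaker-Plancherel formula}\label{sec:WP}
A tempered $\pi$ has the invariant inner product $\langle W,W'\rangle=\int_{N_{n-1}\backslash G_{n-1}}W\overline{W'}$ \cite{Be}. We define $A^\pm_s(\pi):V\to\pi$ by
\[
\langle A^\pm_s(\pi)\xi,W\rangle=I^\pm(s,W,\xi).
\]
This is a $G$-map $V\otimes|\det|^{\frac s2-\frac14}\to\pi$, and it is onto by Lemma \ref{lem:nonzero}. Since $\pi\circ\tau\simeq\overline\pi$, the involution $\kappa_G$ preserves $\pi$, and it is antiunitary there. A change of variables gives
\begin{equation}\label{eq:sym}
A^-_s(\pi)=\kappa_G\,A^+_{1-\bar s}(\pi)\,\kappa .
\end{equation}

We call a function on $\Temp$ \emph{smooth} if it is smooth in $z$ on each family $\sigma_1[z_1]\times\dots\times\sigma_r[z_r]$. By \eqref{eq:Wbound}, the values $(A^\pm_s(\pi)\xi)(g)$ and the inner products of the vectors $A^\pm_s(\pi)\xi$ are smooth in $(s,\pi)$. They vanish outside finitely many components of $\Temp$, because $\xi$ is smooth.

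Let $\mu$ be the Plancherel measure of $G$. It is carried by the regular representations, and near a regular point it is
\begin{equation}\label{eq:mu}
d\mu(\pi)=|\gamma^*(0,\pi,\mathrm{Ad},\psi)|\,dz_1\cdots dz_r ,
\end{equation}
where $\mathrm{Ad}$ is the adjoint action on $\mathfrak{gl}_n(\C)$; see \cite{HII} and \cite[\S2.13]{BP2}. Let $\Phi$ lie in the Harish-Chandra Schwartz space of $(N\backslash G,\psi)$, and define $\Phi_\pi\in\pi$ by $\langle\Phi_\pi,W\rangle=\int_{N\backslash G}\Phi\overline W$. The Whittaker-Plancherel formula (\cite{Del}, \cite[\S6.3]{SV}, and \cite[\S2.14]{BP2} for this normalization) states that
\begin{equation}\label{eq:WP}
\Phi(g)=\int\Phi_\pi(g)\,d\mu(\pi),\qquad\int_{N\backslash G}\Phi\overline{\Phi'}=\int\langle\Phi_\pi,\Phi'_\pi\rangle\,d\mu(\pi).
\end{equation}
By \eqref{eq:Phibound} it applies to $\Phi=\Phi^\pm_\xi|\det|^{\frac s2-\frac14}$ for $0<s<1$, and then $\Phi_\pi=A^\pm_s(\pi)\xi$.

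Tempered representations of $G$ are generic, so they are determined by their cuspidal supports. By the Stone-Weierstrass theorem, the Bernstein center is therefore uniformly dense in the continuous functions on any compact subset of $\Temp$. We say that we \emph{localize} an identity between integrals over $\Temp$ when we apply the Bernstein center to the vectors in it and deduce the identity of the integrands almost everywhere.

\section{The Functional Equation}\label{sec:FE}

\begin{proposition}\label{prop:FE}
There are a constant $\alpha>0$ and a smooth function $\beta:\Temp\to\C$ of absolute value one such that
\[
A^-_s(\pi)=\beta(\pi)\,\alpha^{s-\frac12}\,\gamma(s,\pi^\vee,\Sym^2,\psi)\,A^+_s(\pi)\qquad(0<\mathrm{Re}(s)<1).
\]
If $p\neq2$, then $\alpha=1$.
\end{proposition}

As in \cite{BP1}, we approximate $\pi$ by local components of cusp forms. We need no information about the local factors at the other bad places.

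\subsection{The global integrals}
Let $k$ be a totally imaginary number field with a place $v_0$ such that $k_{v_0}=F$, and let $\A$ be its ring of adeles. In this section $G$, $N$ and so on also denote algebraic groups over $k$. If $b\in\mathcal{O}^\times$ and $d=\diag(b^n,\dots,b)$, then replacing $\psi$ by $\psi(b\,\cdot)$ replaces $W(g)$, $\Phi^+(g)$, $\Phi^-(g)$ by multiples of $W(dg)$, $\Phi^+(dg)$, $\Phi^-(b^{-n-1}dg)$. This only affects $\beta$. So we may assume that $\psi$ is a component of a character of $\A/k$.

For each $m$ there is an irreducible genuine automorphic representation of $\wG_m(\A)$ whose local components are exceptional. Its constant terms along a standard parabolic subgroup $Q$ lie in an exceptional representation of the Levi subgroup, twisted by $\delta_Q^{1/4}$; see \cite[Chapter II]{KP}, \cite{BG} and \cite{Cai}. After quadratic twists, we obtain such representations $\Theta^\sharp$ and $\Theta'$ with components $\theta^\sharp$ and $\theta'$ at $v_0$.

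The $(U_m,\psi)$-coefficient of a form in such a representation is left invariant under $U_{m-1}(F)$ by Proposition \ref{prop:facts}(3). By strong approximation it is invariant under $U_{m-1}(\A)$. It is not identically zero, since $U_m(F)$ acts non-trivially. By induction the Fourier coefficient of type $\cdots(m-1,m)$ is non-zero, and so is its mirror image. We use these coefficients to define $\Phi^\pm_\xi$ on $G(\A)$ for $\xi\in\Theta^\sharp\otimes\Theta'$.

By Lemma \ref{lem:types}(2), for a pure tensor $\xi$ we have $\Phi^\pm_\xi=\Phi^\pm_\infty\prod_{v<\infty}\Phi^\pm_v$. At infinity we use translates of $K$-finite vectors. Each Fourier coefficient is a Whittaker coefficient of a constant term whose Levi subgroup has blocks of size at most two. The exceptional representation of $GL_2(\C)$ is $|\cdot|^{1/4}\times|\cdot|^{-1/4}$, and the usual bounds for its Whittaker functions give
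\[
|\Phi^+_\infty(tk)|\ll_R\delta_n(t)^{1/2}|\det t|^{1/4}\prod_{v\mid\infty}\prod_{i=1}^n(1+|t_i/t_{i+1}|_v)^{-R}\qquad(t_{n+1}=1)
\]
for every $R$. The mirror image holds for $\Phi^-_\infty$. Hence the convergence statements of \S\ref{sec:zeta}, and Lemma \ref{lem:nonzero} with its proof, apply to $G(k_\infty)$.

Fix a finite set $S$ of places that contains $v_0$, another finite place $v_1$, and all places dividing $2\infty$, and outside which $\psi$, $\Theta^\sharp$ and $\Theta'$ are unramified.

\begin{lemma}\label{lem:global}
Let $\Pi$ be a unitary cuspidal representation of $G(\A)$ that is unramified outside a finite set $S'\supset S$. The functions
\[
I^+_{S'}(s,W,\xi)\,L^{S'}(s,\Pi^\vee,\Sym^2)\qquad\text{and}\qquad I^-_{S'}(s,W,\xi)\,L^{S'}(1-s,\Pi,\Sym^2)
\]
have the same meromorphic continuation to $\C$.
\end{lemma}

\begin{proof}
Take $\varphi\in\Pi$, $\vartheta^\sharp\in\Theta^\sharp$ and $\vartheta'\in\Theta'$, spherical outside $S'$. Let $\vartheta_+$ and $\vartheta_-$ be $\vartheta^\sharp$ minus its constant terms along $U_{n+1}$ and $\overline U_{n+1}$, respectively. For a real scalar $y>0$ put
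\[
h_\pm(y)=\int_{G(k)\backslash G(\A)^1}(\overline\varphi\,\vartheta_\pm\vartheta')(yg)\,dg .
\]
By the rapid decay of $\varphi$ and the approximation of $\vartheta^\sharp$ by its constant terms \cite[\S I.2]{MW}, $h_+$ decreases rapidly as $y\to\infty$ and $h_-$ as $y\to0$. The difference $h_+-h_-$ comes from the two constant terms, so it is a finite sum of terms $Cy^a(\log y)^b$. Splitting the integrals at $y=1$, we see that
\[
\int_{G(k)\backslash G(\A)}(\overline\varphi\,\vartheta_\pm\vartheta')(g)\,|\det g|^{\frac s2-\frac14}dg
\]
converges for $\pm\mathrm{Re}(s)\gg0$, and that the two integrals have the same meromorphic continuation.

Now $\vartheta_+$ is the sum over $P_n(k)\backslash G(k)$ of the translates of the $(U_{n+1},\psi)$-coefficient of $\vartheta^\sharp$. We unfold this sum, and then the Whittaker expansion of $\varphi$ over $N(k)\backslash P_n(k)$. For $\mathrm{Re}(s)\gg0$ this is justified by the gauge estimate for $W_\varphi$, and it gives an integral over $N(k)\backslash G(\A)$. Integrate over the columns $U_n,U_{n-1},\dots$ in turn. At each step one theta factor is invariant, and we take the $\psi$-coefficient of the other. The result is $\int_{N(\A)\backslash G(\A)}\Phi^+_\xi\overline{W_\varphi}|\det|^{\frac s2-\frac14}$.

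For $\vartheta_-$ we expand along $\overline U_{n+1}$, with the character $\psi(x_{n+1,1})$, and integrate over rows. This produces the coefficients \eqref{eq:minus} and the same integral with $\Phi^-_\xi$. We conclude by \eqref{eq:unr}.
\end{proof}

\subsection{Approximation by cusp forms}
For $v\in S\smallsetminus\{v_0\}$ we fix a representation $\pi_v$. It is unitary supercuspidal if $v$ is finite, and it is $1\times\dots\times1$ if $v$ is complex. Let $\pi_{v_0}=\pi$ be any tempered representation.

\begin{lemma}\label{lem:approx}
There are finite places $w_i\notin S$ with $q_{w_i}\to\infty$, and unitary cuspidal representations $\Pi_i$ unramified outside $S\cup\{w_i\}$, with the following property. For each $v\in S$, the component $\Pi_{i,v}$ is obtained by twisting the square integrable inducing data of $\pi_v$ by characters $|\det|^{\nu_j}$, where $\nu\to0$ as $i\to\infty$.
\end{lemma}

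\begin{proof}
For $w\notin S$, let $K^S(w)\subset\prod_{v\notin S}K_v$ be the principal congruence subgroup of level $w$. The group $\Gamma_w=G(k)\cap K^S(w)$ is discrete in $G(k_S)$. A given compact set contains no element of $\Gamma_w$ other than $1$ once $q_w$ is large. Periodizing compactly supported functions, we find that for each $M$ the representation $L^2(G(k_S))$ is weakly contained in
\[
\bigoplus_{q_w>M}L^2(\Gamma_w\backslash G(k_S))\subset\bigoplus_{q_w>M}L^2(G(k)\backslash G(\A))^{K^S(w)}.
\]
The same is then true of the tempered representation $\pi_S=\otimes_{v\in S}\pi_v$. Supercuspidality at $v_1$ is an open condition in the unitary dual, and only the cuspidal spectrum satisfies it. We obtain $w_i$ and $\Pi_i$ with $\Pi_{i,S}\to\pi_S$ in the Fell topology.

Fell convergence implies convergence of infinitesimal characters \cite{BD,Tad}. At a complex place $\Pi_{i,v}$ is an irreducible principal series, so it is eventually spherical, with parameter tending to $0$. At a finite place we pass to a subsequence and write $\Pi_{i,v}=\sigma_1|\det|^{\nu_1}\times\dots\times\sigma_r|\det|^{\nu_r}$, with fixed square integrable $\sigma_j$ and convergent $\nu$. By \cite{MS} we have $|\mathrm{Re}(\nu_j)|\le\frac12-\frac1{n^2+1}$. So the induced representation at the limit of $\nu$ is irreducible and generic. It has the cuspidal support of $\pi_v$, and hence it is $\pi_v$.
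\end{proof}

\subsection{Proof of the functional equation}

\begin{proof}[Proof of Proposition \ref{prop:FE}]
Write $\gamma_v(s)=\gamma(s,\Pi_{i,v}^\vee,\Sym^2,\psi_v)$, $w=w_i$ and $S'=S\cup\{w\}$. By \cite{Sh} and \cite{CST},
\[
L^{S'}(s,\Pi_i^\vee,\Sym^2)=\prod_{v\in S'}\gamma_v(s)\cdot L^{S'}(1-s,\Pi_i,\Sym^2).
\]
Extend $W\in\pi_S$ to vectors $W_i\in\Pi_{i,S}$ as in \eqref{eq:Wbound}, using spherical vectors at infinity. Fix a small $\varepsilon>0$. For large $i$, the integral $I^+_S(s,W_i,\xi)$ converges for $\mathrm{Re}(s)>\varepsilon$, and $I^-_S(s,W_i,\xi)$ for $\mathrm{Re}(s)<1-\varepsilon$. By Lemmas \ref{lem:nonzero} and \ref{lem:global}, the integrals $I^\pm_w$ continue meromorphically to these half-planes. Choose data at $w$ with $I_w^-\neq0$, and put $R_i=\gamma_wI^+_w/I^-_w$. For all $W$ and $\xi$ we get
\begin{equation}\label{eq:Ri}
I^-_S(s,W_i,\xi)=R_i(s)\prod_{v\in S}\gamma_v(s)\cdot I^+_S(s,W_i,\xi)\qquad(\varepsilon<\mathrm{Re}(s)<1-\varepsilon).
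\end{equation}
The function $R_i$ has the period $4\pi\sqrt{-1}/\log q_{w_i}$, which tends to $0$.

By \eqref{eq:Wbound}, the other terms of \eqref{eq:Ri} converge locally uniformly to the corresponding terms for $\pi_S$. The $\gamma$-factors of $\pi_S$ have no zeros or poles in the strip. So by Lemma \ref{lem:nonzero}, the $R_i$ converge uniformly on some disc. A uniform limit of holomorphic functions with periods tending to $0$ is constant. Hence \eqref{eq:Ri} holds for $\pi_S$ with a constant $R(\pi)$ in place of $R_i$, first on the disc and then for $0<\mathrm{Re}(s)<1$. Lemma \ref{lem:nonzero} shows that $R(\pi)\neq0$.

Now fix data at $S\smallsetminus\{v_0\}$, independent of $\pi$, for which $I^-$ is not identically zero. We obtain
\[
A^-_s(\pi)=R(\pi)E(s)\,\gamma(s,\pi^\vee,\Sym^2,\psi)\,A^+_s(\pi),
\]
where $E\ne0$ is meromorphic and independent of $\pi$. Twisting $\pi$ by $|\det|^{y}$, with $y$ imaginary, replaces $s$ by $s-2y$ in the integrals and in the $\gamma$-factor. So $E(s-2y)/E(s)$ is constant in $s$, and therefore $E'/E$ is constant. The twist is trivial for $y=2\pi\sqrt{-1}/\log q$, so $E$ has an imaginary period. Thus $E$ is a multiple of $\alpha^s$ with $\alpha>0$.

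This is the required formula for some function $\beta$, which is smooth because $A^+_{1/2}(\pi)\ne0$. By Proposition \ref{prop:isom} and \eqref{eq:WP},
\[
\int\|A^-_{1/2}(\pi)\xi\|^2d\mu(\pi)=\|\xi\|^2=\int\|A^+_{1/2}(\pi)\xi\|^2d\mu(\pi).
\]
We localize and use $|\gamma(\frac12,\pi^\vee,\Sym^2,\psi)|=1$ to get $|\beta|=1$.

Finally let $p\ne2$. A quadratic twist of $\theta^\sharp$ or $\theta'$ amounts to the same twist of $\pi$, so it does not change $\alpha$. We may thus take all data spherical, and \eqref{eq:unr} gives $\alpha=1$.
\end{proof}

\section{The Plancherel Formula}\label{sec:Pl}

\subsection{A limit of measures}
The next proposition is a variant of the spectral limits of Beuzart-Plessis \cite{BP2,BP3}, in which the central character is fixed and a residue is taken. We let a central element tend to zero instead, which reduces the proof to classical branching rules. For regular $\pi\in\TO$ put
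\[
e(\pi)=|\gamma^*(0,\pi,\Sym^2,\psi)|\big/\gamma^*(0,\pi,\Sym^2,\psi).
\]

\begin{proposition}\label{prop:limit}
The measure $\mu_O$ is a Radon measure with support $\TO$. For every smooth compactly supported function $h$ on $[0,\frac12]\times\Temp$, we have
\[
\lim_{j\to\infty}\lim_{s\to0^+}\int_{\Temp}\frac{h(s,\pi)\,\omega_\pi(\varpi)^{2j}}{\gamma(s,\pi^\vee,\Sym^2,\psi)}\,d\mu(\pi)=\int_{\TO}h(0,\pi)\,e(\pi)\,d\mu_O(\pi).
\]
\end{proposition}

\begin{proof}
By a partition of unity we may assume that $h$ is supported near a point $\pi_0$. Let $m_\sigma$ be the multiplicity of a square integrable representation $\sigma$ of $G_{n_\sigma}$ in the inducing data of $\pi_0$. The compact group $H=\prod_\sigma U(m_\sigma)$ acts on $\phi_{\pi_0}=\bigoplus\phi_\sigma\otimes\C^{m_\sigma}$. An element $z$ of its diagonal torus gives a twist $\pi_z$ of the inducing data. In this way a neighborhood of $\pi_0$ is identified with the set of conjugacy classes of $H$ near $1$.

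For an irreducible tempered parameter $\phi$, the factor $\gamma(s,\phi,\psi)$ is regular at $s=0$. It vanishes there only if $\phi$ is trivial, and the zero is then simple. By \eqref{eq:mu} and Weyl's integration formula, $\mu$ is therefore $a(z)$ times the image of the Haar probability measure of $H$, with $a$ smooth and positive near $1$. In the same way
\[
\gamma(s,\pi_z^\vee,\Sym^2,\psi)^{-1}=b(s,z)\det(1-q^{-s}z^{-1}\mid Y)^{-1},
\]
with $b$ smooth near $(0,1)$. Here $Y$ is the space of invariants of $\Sym^2\phi_{\pi_0}$, namely
\[
Y=\bigoplus_{\sigma\text{ orthogonal}}\Sym^2\C^{m_\sigma}\oplus\bigoplus_{\sigma\text{ symplectic}}\wedge^2\C^{m_\sigma}\oplus\bigoplus_{\{\sigma,\sigma^\vee\},\ \sigma\not\simeq\sigma^\vee}\C^{m_\sigma}\otimes\C^{m_{\sigma^\vee}} .
\]
The symmetric algebra of $Y$ is multiplicity free under $H$ \cite[\S5.7]{GW}. Its set $\Lambda^+$ of highest weights consists of the tuples of partitions $(\lambda_\sigma)$ such that, in the three respective cases, $\lambda_\sigma$ has even rows, $\lambda_\sigma$ has even columns, and $\lambda_\sigma=\lambda_{\sigma^\vee}$.

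Put $f_s(z)=h(s,\pi_z)a(z)b(s,z)$, and let $\widehat f_s(\lambda)$ be its coefficients with respect to the irreducible characters of $H$. They decrease rapidly in $\lambda$, uniformly in $s$. We have $\omega_{\pi_z}(\varpi)^2=\omega_{\pi_0}(\varpi)^2\chi(z)$, where $\chi=\prod_\sigma\det_\sigma^{2n_\sigma}$. So the integral on the left is
\[
\omega_{\pi_0}(\varpi)^{2j}\sum_{\lambda\in\Lambda^+}q^{-s|\lambda|/2}\widehat f_s(\lambda-j\chi),\qquad\text{which tends to}\qquad\omega_{\pi_0}(\varpi)^{2j}\sum_{\lambda\in\Lambda^+-j\chi}\widehat f_0(\lambda)
\]
as $s\to0^+$.

Suppose that $\pi_0\notin\TO$. Then there is a $\sigma$ with $m_\sigma>m_{\sigma^\vee}$, or a symplectic $\sigma$ with $m_\sigma$ odd. The last entry of $\lambda_\sigma$ vanishes on $\Lambda^+$. So $\Lambda^+-j\chi$ eventually avoids every finite set, and the limit in $j$ is $0$.

Suppose that $\pi_0\in\TO$. Then $\omega_{\pi_0}^2=1$, and $\Lambda^+-j\chi$ increases to the set $\Lambda$ of all dominant weights such that, in the three cases, the entries of $\lambda_\sigma$ are even, they are equal in consecutive pairs, and $\lambda_\sigma=\lambda_{\sigma^\vee}$. Let $H_0\subset H$ be the corresponding product of the groups $O(m_\sigma)$, $USp(m_\sigma)$ and $\{(g,\overline g):g\in U(m_\sigma)\}$. The representation of highest weight $\lambda$ has one line of $H_0$-fixed vectors if $\lambda\in\Lambda$, and none otherwise \cite[\S12.3]{GW}. The limit is therefore
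\begin{equation}\label{eq:H0}
\sum_{\lambda\in\Lambda}\widehat f_0(\lambda)=\int_{H_0}f_0(g)\,dg,
\end{equation}
where $H_0$ has mass one.

Almost every element of $H_0$ has distinct eigenvalues in each $U(m_\sigma)$. Hence the left side of the proposition is the integral of $h(0,\cdot)$ against a complex Radon measure carried by the regular part of $\TO$. It remains to compute this measure near a regular $\pi_0\in\TO$. There $H$ is a torus, and $H_0$ is a product of circles and of copies of $\{\pm1\}$, which account for the $dz_i$ and the power of $2$ in \eqref{eq:muO}. For $z\in H_0$ near $1$ we have $a(z)=|\gamma^*(0,\pi_z,\mathrm{Ad},\psi)|$. Also $b(0,z)=\gamma^*(0,\pi_z,\Sym^2,\psi)^{-1}$, because $z$ acts trivially on $Y$. Since $\mathrm{Ad}=\Sym^2\oplus\wedge^2$ on self-dual parameters, \eqref{eq:H0} is the integral against $e\,d\mu_O$.

As $|e|=1$, the measure $\mu_O$ is Radon. Its support is $\TO$, because the regular points are dense there.
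\end{proof}

\subsection{Passage to the Jacquet module}
Consider the representations of $\wG_n$
\[
J^+=\theta^\sharp_{U_{n+1}}\otimes|\det|^{-1/4},\qquad J^-=\theta^\sharp_{\overline U_{n+1}}\otimes|\det|^{1/4}.
\]
By Proposition \ref{prop:facts}(2), each is the sum of all exceptional representations of $\wG_n$, taken once. Let $j^\pm$ denote the projections $\theta^\sharp\to J^\pm$, and also $V\to J^\pm\otimes\theta'$. Put $z_j=\fs(\varpi^{2j}I_n)$, which acts trivially on $\theta'$ and on $J^\pm$. Casselman's pairing is the non-degenerate invariant sesquilinear pairing of $J^+$ with $J^-$ such that
\[
\langle\theta^\sharp(z_j)u,u'\rangle=|\det z_j|^{1/4}\langle j^+u,j^-u'\rangle\qquad\text{for large }j.
\]
For regular $\pi\in\TO$ we put $\zeta(\pi)=e(\pi)/\beta(\pi)$. This function is continuous and has absolute value one.

\begin{proposition}\label{prop:key}
For $\xi,\xi'\in V$ we have
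\begin{align}
\langle j^+\xi,j^-\xi'\rangle&=\alpha^{1/2}\int_{\TO}\langle A^-_0(\pi)\xi,A^+_1(\pi)\xi'\rangle\,\zeta(\pi)\,d\mu_O(\pi),\label{eq:key}\\
\lim_{j\to\infty}|\det z_j|^{-1/4}\Phi^+_\xi(z_j)&=\alpha^{1/2}\int_{\TO}(A^-_0(\pi)\xi)(1)\,\zeta(\pi)\,d\mu_O(\pi).\label{eq:key2}
\end{align}
For every $\pi\in\TO$, the map $A^-_0(\pi)$ factors through $j^+$, and $A^+_1(\pi)$ factors through $j^-$.
\end{proposition}

\begin{proof}
Let $0<s<\frac12$. By Proposition \ref{prop:isom}, $\langle z_j\xi,\xi'\rangle$ is the inner product of $\Phi^+_{z_j\xi}|\det|^{\frac s2-\frac14}$ and $\Phi^+_{\xi'}|\det|^{\frac14-\frac s2}$. So \eqref{eq:WP} and Proposition \ref{prop:FE} give
\begin{align*}
|\det z_j|^{\frac s2-\frac14}\langle z_j\xi,\xi'\rangle&=\int\omega_\pi(\varpi)^{2j}\langle A^+_s(\pi)\xi,A^+_{1-s}(\pi)\xi'\rangle\,d\mu(\pi)\\
&=\alpha^{\frac12-s}\int\frac{\omega_\pi(\varpi)^{2j}\langle A^-_s(\pi)\xi,A^+_{1-s}(\pi)\xi'\rangle}{\beta(\pi)\,\gamma(s,\pi^\vee,\Sym^2,\psi)}\,d\mu(\pi).
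\end{align*}
The last inner product is smooth for $s<1$. We let $s\to0$ and then $j\to\infty$, and Proposition \ref{prop:limit} gives \eqref{eq:key}. The first formula of \eqref{eq:WP} gives \eqref{eq:key2} in the same way.

Suppose that $j^+\xi=0$. The kernel of $j^+$ is a submodule of $V\otimes|\det|^{-1/4}$, so we can localize \eqref{eq:key}. We find that $\langle A^-_0(\pi)\xi,A^+_1(\pi)\xi'\rangle$ vanishes almost everywhere, and hence on all of $\TO$ by continuity. Since $A^+_1(\pi)$ is onto, $A^-_0(\pi)\xi=0$. The other assertion is symmetric.
\end{proof}

\subsection{Proof of the Plancherel formula}
Let $\theta$ be an exceptional representation of $\wG_n$ with an inner product. Choose embeddings $i^\pm:\theta\to J^\pm$ such that $\langle i^+v,i^-v'\rangle=\langle v,v'\rangle$. The operator $\kappa$ on $\theta^\sharp$ induces an antilinear bijection $J^+\to J^-$ that intertwines $g$ with $\tau g$. By Lemma \ref{lem:kappa} it maps $i^+\theta$ to $i^-\theta$, and $(i^-)^{-1}\kappa\,i^+$ is a multiple of the operator $\kappa$ on $\theta$. Replacing $(i^+,i^-)$ by $(b\,i^+,b^{-1}i^-)$ for a suitable $b>0$, we make $(i^-)^{-1}\kappa\,i^+$ antiunitary. This determines $i^\pm$ up to a common phase.

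\begin{definition}\label{def:T}
For $\pi\in\TO$ we define $G$-maps $\cT_\pi,\cT^-_\pi:\theta\otimes\theta'\to\pi$ by
\[
\cT_\pi x=A^+_1(\pi)\xi\quad\text{if }j^-\xi=(i^-\otimes1)x,\qquad\cT^-_\pi x=A^-_0(\pi)\xi\quad\text{if }j^+\xi=(i^+\otimes1)x .
\]
Thus $\langle\cT_\pi x,W\rangle=I^+(1,W,\xi)$.
\end{definition}

\begin{proof}[Proof of Theorem \ref{thm:1}]
If $n$ is even, then $J^\pm=i^\pm\theta$. If $n$ is odd, the exceptional summands of $J^\pm$ have distinct central characters. In both cases Lemma \ref{lem:nonzero} shows that $\cT_\pi$ and $\cT^-_\pi$ are onto for $\pi\in X$, and they vanish for $\pi\notin X$. So \eqref{eq:key} becomes
\[
\langle x,x'\rangle=\alpha^{1/2}\int_X\zeta(\pi)\langle\cT^-_\pi x,\cT_\pi x'\rangle\,d\mu_O(\pi).
\]
We localize the inequality $\langle x,x\rangle\ge0$. By continuity, the integrand is a positive semidefinite Hermitian form for every regular $\pi\in X$. Its left kernel $\ker\cT^-_\pi$ therefore equals its right kernel $\ker\cT_\pi$. By Schur's lemma, $\zeta(\pi)\cT^-_\pi=r\,\cT_\pi$ with $r>0$.

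By \eqref{eq:sym} and the choice of $i^\pm$, we have $\cT^-_\pi=\kappa_G\cT_\pi\kappa_0$, where $\kappa_0$ is an antiunitary operator on $\theta\otimes\theta'$ with scalar square. Thus $\|\cT_\pi\kappa_0x\|=r\|\cT_\pi x\|$. Applying this twice gives $r=1$, that is,
\begin{equation}\label{eq:Tpm}
\zeta(\pi)\,\cT^-_\pi=\cT_\pi .
\end{equation}
This proves the inner product formula with $c=\alpha^{1/2}$.

We obtain a $G$-embedding of $\theta\widehat\otimes\theta'$ into $\int_X^\oplus\pi\,d\mu_O(\pi)$ that is isometric up to a scalar. Its image is closed, and the smooth vectors in it are stable under the Bernstein center. So the image is stable under multiplication by $C_c(X)$, and it is a direct integral of closed subspaces. These are the full fibers, since each $\cT_\pi$ is onto.
\end{proof}

We record a consequence of \eqref{eq:key2}. For $\xi=u\otimes v'$, its left side is $\lambda(v')$ times
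\[
\lim_{j\to\infty}|\det z_j|^{-1/4}\lambda(\theta^\sharp(z_j)u).
\]
By Proposition \ref{prop:key} this limit depends only on $j^+u$. Through $i^+$ it defines a functional $\lambda_0$ on $\theta$. Since $z_j$ commutes with $N$, the type of $\lambda_0$ is $\cdots(n-2,n-1)(n)$. With \eqref{eq:Tpm} we get
\begin{equation}\label{eq:inv}
\lambda_0(\theta(g)v)\,\lambda(\theta'(g)v')=c\int_X\cT_\pi(v\otimes v')(g)\,d\mu_O(\pi)\qquad(g\in G).
\end{equation}

\section{Symmetric and Exterior Squares}\label{sec:sign}

Let $\theta'=\theta$. Theorem \ref{thm:2} is trivial for $n=1$, so let $n\geq2$. Yamana \cite[Theorem 2.14]{Ya} proved that
\begin{equation}\label{eq:Yamana}
\dim\mathrm{Hom}_G(\theta\otimes\theta,\pi)\le1\qquad\text{for every irreducible unitary }\pi .
\end{equation}
Hence $\cT_\pi(v'\otimes v)=\sgn(\pi)\cT_\pi(v\otimes v')$ for a continuous function $\sgn:X\to\{\pm1\}$. We compute it by showing that the functional equation of the standard $L$-function interchanges the two factors on the left of \eqref{eq:inv}.

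\subsection{Exchange of roots}

\begin{lemma}\label{lem:move}
If $f$ has type $\cdots(1)(i,i+1)\cdots$, then
\[
f'(v)=\int_Ff(\theta(e_{i1}(x))v)\,dx
\]
has type $\cdots(i,i+1)(1)\cdots$, with the other blocks unchanged. The integrand has compact support.
\end{lemma}

\begin{proof}
Translating $v$ by $e_{1,i+1}(y)$ multiplies the integrand by $\psi(xy)$, so the support is compact. The functional $f'$ is invariant under $e_{i1}$, and it transforms by $\psi$ under $e_{i,i+1}$, which commutes with $e_{i1}$. The positive root groups $e_{ab}$ with $\{a,b\}\not\subset\{1,i,i+1\}$ are the same for both orderings. They generate a group that is normalized by $e_{i1}$, together with its character, so $f'$ behaves correctly under them.

There remains the root group $e_{i+1,1}$, which is simple for the new ordering. It acts on the twisted Jacquet module with respect to all the other positive root groups. By Lemma \ref{lem:types}(1), this module has no quotient on which $e_{i+1,1}$ acts by a non-trivial character. So the action is trivial.
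\end{proof}

Put $d(a)=\diag(a,1,\dots,1)$, and let $w$ be the permutation matrix $\left(\begin{smallmatrix}0&I_{n-1}\\1&0\end{smallmatrix}\right)$. For a Whittaker function $W$ on $G$, consider
\begin{align*}
\Psi_0(W)&=\int_{F^{n-2}}\int_{F^\times}W\big(d(a)\,e_{21}(x_2)\cdots e_{n-1,1}(x_{n-1})\big)\,|a|^{1-\frac n2}\,d^\times a\,dx,\\
\Psi_1(W)&=\int_{F^\times}W(w\,d(a))\,|a|^{\frac n2-1}\,d^\times a .
\end{align*}
The $x_i$ range over a compact set that depends only on an open subgroup fixing $W$ \cite[Lemma 2.6]{JPSS}. For $W$ in a tempered representation $\pi$ the integrals converge absolutely, and uniformly in families, by \eqref{eq:Wbound}. The functional equation for $GL_n\times GL_1$ \cite[Theorem 2.7]{JPSS} at $s=\frac12$ states, for self-dual $\pi$, that
\begin{equation}\label{eq:JPSS}
\Psi_1=\varepsilon(\tfrac12,\pi,\psi)\,\Psi_0\ne0\qquad\text{on }\pi .
\end{equation}

One of the functionals $\lambda$ and $\lambda_0$ has type $(1,2)(3,4)\cdots$, and the other has type $(1)(2,3)\cdots$. Call them $f_1$ and $f_2$, in this order. For $x\in\theta\otimes\theta$ put
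\[
W^{12}_x(g)=(f_1\otimes f_2)(gx),\qquad W^{21}_x(g)=(f_2\otimes f_1)(gx).
\]

\begin{proposition}\label{prop:flip}
On each eigenspace of $Z$ in $\theta\otimes\theta$, the functionals $x\mapsto\Psi_0(W^{12}_x)$ and $x\mapsto\Psi_1(W^{21}_x)$ are linearly dependent.
\end{proposition}

\begin{proof}
Consider the types $(2)(3,4)\cdots$ and $(2,3)(4,5)\cdots$ for the ordering $2,\dots,n,1$. They are the types of $f_2\circ\theta(\fs(w))$ and $f_1\circ\theta(\fs(w))$. Exactly one of them ends with the block $(n,1)$, and the other ends with $(1)$. Replace the block $(n,1)$ by $(1)(n)$, and let $E_1$ and $E_2$ be the spaces of functionals of the two resulting types. We first show that both of our functionals lie in $E_1\otimes E_2$.

Let $W$ be a Whittaker function of $\theta_2$ and let $\eta^2=1$. The integrals
\begin{equation}\label{eq:GL2}
\int_{F^\times}W(\fs(\diag(a,1)))\,\eta(a)|a|^{\frac14}d^\times a,\qquad\int_{F^\times}W(\fs(\diag(1,a)))\,\eta(a)|a|^{-\frac14}d^\times a
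\end{equation}
are invariant under right translation of $W$ by lower unipotent matrices. For the first, this is the last assertion of Proposition \ref{prop:key} with $n=1$. The second is its mirror image.

In $\Psi_1(W^{21}_x)$, apply Lemma \ref{lem:types}(3) to the factor ending with $(1)$, and Lemma \ref{lem:types}(4) to the factor ending with $(n,1)$. The total exponent of $|a|$ is $\frac n2-1-\frac{n-1}4-\frac{n-2}4=-\frac14$. So we meet a finite sum of the second integrals in \eqref{eq:GL2}, and they turn $(n,1)$ into $(1)(n)$. The functional lies in $E_1\otimes E_2$.

In the same way, the integral over $a$ in $\Psi_0(W^{12}_x)$ gives a finite sum of tensors of the types
\[
(2)(1)(3,4)(5,6)\cdots\qquad\text{and}\qquad(1)(2,3)(4,5)\cdots .
\]
We integrate over $x_2,\dots,x_{n-1}$ in this order. Just before the integration over $x_i$, the block $(1)$ immediately follows the index $i$ in one factor, and it immediately precedes the block $(i,i+1)$ in the other. The former factor is invariant under $e_{i1}$. In the latter, the integration moves $(1)$ past $(i,i+1)$ by Lemma \ref{lem:move}. This restores the situation for $i+1$, with the two factors exchanging roles. At the end one type finishes with $(1)$ and the other with $(1)(n)$. So this functional also lies in $E_1\otimes E_2$.

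Both functionals transform under $d(a)$ by $|a|^{1-\frac n2}$. It is now enough to show that $E_1\otimes E_2$ is a direct sum of lines permuted transitively by $Z$ and the $d(a)$, for then each joint eigenspace has dimension at most one. Let $E$ be the one of $E_1,E_2$ whose type ends with $(1)(n)$, and let $E'$ be the other. We use Proposition \ref{prop:facts}(2) and Lemma \ref{lem:types}(2).

Let $n$ be odd. Then $E'$ is a line. Removing $(n)$ and $(1)$ shows that $E$ is a sum of lines indexed by the exceptional representations of rank $n-2$ on the indices $2,\dots,n-1$. The element $d(a)$ twists these representations by $\chi_a\circ\det$, so the action is transitive.

Let $n$ be even. Removing the last block shows that each of $E$ and $E'$ is a sum of lines indexed by the exceptional representations of rank $n-1$. A scalar $z$ twists both indices by $\chi_z\circ\det$. The element $d(a)$ twists the index for $E'$ by $\chi_a\circ\det$. It fixes the index for $E$, because it lies in the group of rank $n-1$ concerned. Again the action is transitive.
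\end{proof}

\subsection{Proof of the dichotomy}

\begin{proof}[Proof of Theorem \ref{thm:2}]
Fix a quadratic character $\eta$ such that $X_\eta=\{\pi\in X:\omega_\pi=\eta\}$ is non-empty. Let $x$ lie in the $\eta$-eigenspace of $Z$. By \eqref{eq:inv} there is a function $b$, equal to $c$ or to $c\cdot\sgn$, such that
\[
W^{12}_x=\int_{X_\eta}b(\pi)\,\cT_\pi x\,d\mu_O(\pi),\qquad W^{21}_x=\int_{X_\eta}b(\pi)\,\sgn(\pi)\,\cT_\pi x\,d\mu_O(\pi).
\]
By Proposition \ref{prop:flip} and \eqref{eq:JPSS}, there are constants $c_0,c_1$, not both zero, with
\[
\int_{X_\eta}\big(c_0+c_1\,\sgn(\pi)\,\varepsilon(\tfrac12,\pi,\psi)\big)\,b(\pi)\,\Psi_0(\cT_\pi x)\,d\mu_O(\pi)=0
\]
for all such $x$. The integrand is continuous, and $\Psi_0\circ\cT_\pi\ne0$. By localization, $\sgn(\pi)\varepsilon(\frac12,\pi,\psi)$ is constant on $X_\eta$. So $\sgn(\pi)\epsilon(\pi)$ is constant on $X_\eta$, and it remains to evaluate it at one point.

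Let $\pi_0=\chi_{a_1}\times\dots\times\chi_{a_n}$, where $(a_1,\dots,a_n)$ begins with $(1)$ if $n$ is odd and with $(a,1)$ if $n$ is even, and continues with $l$ copies of $(-1,1)$. Then $\pi_0\in\TO$ and $\epsilon(\pi_0)=1$. For even $n$ we choose $a$ so that $\omega_{\pi_0}=\eta$.

Write $\theta_N=\varrho\otimes\delta_n^{1/4}$. The representation $\varrho\otimes\varrho$ factors through $T/T^2$. By \eqref{eq:cocycle}, the multiplicity of $\chi_{a_1}\otimes\dots\otimes\chi_{a_n}$ in $\Sym^2\varrho$, minus its multiplicity in $\wedge^2\varrho$, is a positive multiple of
\[
\Sigma_n=\sum_{t\in T/T^2}\ \prod_{i<j}(t_i,t_j)_F\prod_i(a_i,t_i)_F .
\]
Let $n\ge3$ and $D=t_1\cdots t_{n-2}$. The factors that involve $t_{n-1}$ or $t_n$ are
\[
(-D,t_{n-1})_F\,(Dt_{n-1},t_n)_F .
\]
The sum over $t_n$ forces $t_{n-1}=D$, and $(-D,D)_F=1$. Hence $\Sigma_n=[F^\times:(F^{\times})^2]\,\Sigma_{n-2}$. Since $\Sigma_1=\Sigma_2=[F^\times:(F^{\times})^2]$, we have $\Sigma_n>0$.

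So our character is a quotient of $\Sym^2\varrho$. Compose this quotient map with $\theta\otimes\theta\to\theta_N\otimes\theta_N$ and apply Frobenius reciprocity. We get a non-zero symmetric $G$-map $\theta\otimes\theta\to\pi_0$. In particular $\pi_0\in X=X_\eta$ when $n$ is odd. By \eqref{eq:Yamana} this map is a multiple of $\cT_{\pi_0}$. Therefore $\sgn(\pi_0)=1=\epsilon(\pi_0)$, and $\sgn=\epsilon$ on $X$. The statement about $\Sym^2\theta$ and $\wedge^2\theta$ follows from Theorem \ref{thm:1}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BJ} D. Ban and C. Jantzen, \emph{The Langlands quotient theorem for finite central extensions of $p$-adic groups}, Glas. Mat. Ser. III \textbf{48} (2013), 313--334.

\bibitem{BLS} W. D. Banks, J. Levy, and M. R. Sepanski, \emph{Block-compatible metaplectic cocycles}, J. Reine Angew. Math. \textbf{507} (1999), 131--163.

\bibitem{BD} P. Bernat and J. Dixmier, \emph{Sur le dual d'un groupe de Lie}, C. R. Acad. Sci. Paris \textbf{250} (1960), 1778--1779.

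\bibitem{Be} J. N. Bernstein, \emph{$P$-invariant distributions on $GL(N)$ and the classification of unitary representations of $GL(N)$ (non-Archimedean case)}, Lecture Notes in Math. \textbf{1041}, Springer, 1984, 50--102.

\bibitem{BZ} I. N. Bernstein and A. V. Zelevinsky, \emph{Induced representations of reductive $p$-adic groups. I}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{10} (1977), 441--472.

\bibitem{BP1} R. Beuzart-Plessis, \emph{Archimedean theory and $\epsilon$-factors for the Asai Rankin-Selberg integrals}, Relative Trace Formulas, Simons Symp., Springer, 2021; arXiv:1812.00053.

\bibitem{BP2} R. Beuzart-Plessis, \emph{Plancherel formula for $GL_n(F)\backslash GL_n(E)$ and applications to the Ichino-Ikeda and formal degree conjectures for unitary groups}, Invent. Math. \textbf{225} (2021), 159--297.

\bibitem{BP3} R. Beuzart-Plessis, \emph{The Hiraga-Ichino-Ikeda conjecture on formal degrees for classical groups}, arXiv:2508.08470.

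\bibitem{BG} D. Bump and D. Ginzburg, \emph{Symmetric square $L$-functions on $GL(r)$}, Ann. of Math. (2) \textbf{136} (1992), 137--205.

\bibitem{Cai} Y. Cai, \emph{Fourier coefficients for theta representations on covers of general linear groups}, Trans. Amer. Math. Soc. \textbf{371} (2019), 7585--7626.

\bibitem{Cas} W. Casselman, \emph{Introduction to the theory of admissible representations of $p$-adic reductive groups}, notes, 1995.

\bibitem{CST} J. W. Cogdell, F. Shahidi, and T.-L. Tsai, \emph{Local Langlands correspondence for $GL_n$ and the exterior and symmetric square $\varepsilon$-factors}, Duke Math. J. \textbf{166} (2017), 2053--2132.

\bibitem{De} P. Deligne, \emph{Les constantes locales de l'\'equation fonctionnelle de la fonction $L$ d'Artin d'une repr\'esentation orthogonale}, Invent. Math. \textbf{35} (1976), 299--316.

\bibitem{Del} P. Delorme, \emph{Formule de Plancherel pour les fonctions de Whittaker sur un groupe r\'eductif $p$-adique}, Ann. Inst. Fourier (Grenoble) \textbf{63} (2013), 155--217.

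\bibitem{Du} N. Duhamel, \emph{Formule de Plancherel sur $GL_n\times GL_n\backslash GL_{2n}$}, arXiv:1912.08497.

\bibitem{GGP} W. T. Gan, B. H. Gross, and D. Prasad, \emph{Symplectic local root numbers, central critical $L$-values, and restriction problems in the representation theory of classical groups}, Ast\'erisque \textbf{346} (2012), 1--109.

\bibitem{GPS} S. Gelbart and I. I. Piatetski-Shapiro, \emph{Distinguished representations and modular forms of half-integral weight}, Invent. Math. \textbf{59} (1980), 145--188.

\bibitem{GW} R. Goodman and N. R. Wallach, \emph{Symmetry, representations, and invariants}, Grad. Texts in Math. \textbf{255}, Springer, 2009.

\bibitem{HII} K. Hiraga, A. Ichino, and T. Ikeda, \emph{Formal degrees and adjoint $\gamma$-factors}, J. Amer. Math. Soc. \textbf{21} (2008), 283--304.

\bibitem{JPSS} H. Jacquet, I. I. Piatetski-Shapiro, and J. A. Shalika, \emph{Rankin-Selberg convolutions}, Amer. J. Math. \textbf{105} (1983), 367--464.

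\bibitem{Jo} Y. Jo, \emph{Rankin-Selberg integrals for local symmetric square factors on $GL(2)$}, arXiv:2008.07379.

\bibitem{Ka99} A. C. Kable, \emph{The main involutions of the metaplectic group}, Proc. Amer. Math. Soc. \textbf{127} (1999), 955--962.

\bibitem{Ka01} A. C. Kable, \emph{The tensor product of exceptional representations on the general linear group}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{34} (2001), 741--769.

\bibitem{Kap} E. Kaplan, \emph{The characterization of theta-distinguished representations of $GL(n)$}, Israel J. Math. \textbf{222} (2017), 551--598.

\bibitem{KY} E. Kaplan and S. Yamana, \emph{Twisted symmetric square $L$-functions for $GL_n$ and invariant trilinear forms}, Math. Z. \textbf{285} (2017), 739--793.

\bibitem{KP} D. A. Kazhdan and S. J. Patterson, \emph{Metaplectic forms}, Inst. Hautes \'Etudes Sci. Publ. Math. \textbf{59} (1984), 35--142.

\bibitem{LM} E. Lapid and Z. Mao, \emph{On an analogue of the Ichino-Ikeda conjecture for Whittaker coefficients on the metaplectic group}, Algebra Number Theory \textbf{11} (2017), 713--765.

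\bibitem{MW} C. M{\oe}glin and J.-L. Waldspurger, \emph{Spectral decomposition and Eisenstein series}, Cambridge Tracts in Math. \textbf{113}, Cambridge Univ. Press, 1995.

\bibitem{MS} W. M\"uller and B. Speh, \emph{Absolute convergence of the spectral side of the Arthur trace formula for $GL_n$}, Geom. Funct. Anal. \textbf{14} (2004), 58--93.

\bibitem{Pr} D. Prasad, \emph{Invariant forms for representations of $GL_2$ over a local field}, Amer. J. Math. \textbf{114} (1992), 1317--1363.

\bibitem{SV} Y. Sakellaridis and A. Venkatesh, \emph{Periods and harmonic analysis on spherical varieties}, Ast\'erisque \textbf{396} (2017).

\bibitem{Sa} G. Savin, \emph{On the tensor product of theta representations of $GL_3$}, Pacific J. Math. \textbf{154} (1992), no. 2.

\bibitem{Sh} F. Shahidi, \emph{A proof of Langlands' conjecture on Plancherel measures; complementary series for $p$-adic groups}, Ann. of Math. (2) \textbf{132} (1990), 273--330.

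\bibitem{Tad} M. Tadi\'c, \emph{Geometry of dual spaces of reductive groups (non-Archimedean case)}, J. Analyse Math. \textbf{51} (1988), 139--181.

\bibitem{Tak} S. Takeda, \emph{The twisted symmetric square $L$-function of $GL(r)$}, Duke Math. J. \textbf{163} (2014), 175--266.

\bibitem{Ya} S. Yamana, \emph{Local symmetric square $L$-factors of representations of general linear groups}, Pacific J. Math. \textbf{286} (2017), 215--256.

\end{thebibliography}

\end{document}
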